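# Divisors in the Chow ring of hyper-Kähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Beauville's weak splitting conjecture for all projective hyper-Kähler varieties with $b_2\neq 4$, of any dimension and deformation type: a polynomial in divisor classes which vanishes in cohomology vanishes in the rational Chow ring. The main step is to show that every such variety with $b_2\geq 5$ has a twisted Fourier–Mukai partner for which the kernel is a vector bundle. The kernel is built from two Lagrangian fibrations by means of a deformation quantization.

## 1. Introduction

The motive of a hyper-Kähler variety is expected to be controlled by its second cohomology. For André motives and Galois representations this is now known in great generality, by work of Floccari [Flo22] and of Ito–Zou [IZ26]. The corresponding question for Chow motives is raised in [Flo22]. Much less is known about it, because one has few ways to produce cycles or rational equivalences on a hyper-Kähler variety of unspecified type.

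The first test concerns divisors. Let $X$ have dimension $2n$ and Beauville–Bogomolov form $q$. By a theorem of Verbitsky and Bogomolov, the cohomological relations among divisor classes are generated by $D^{n+1}=0$, for $D\in \mathrm{NS}(X)_{\mathbb C}$ with $q(D)=0$. Beauville's *weak splitting conjecture* [Bea07] predicts that these relations hold in the Chow ring.

**Theorem 1.1** (= Theorem 3.4)**.** *Let $X$ be a complex projective hyper-Kähler variety with $b_2(X)\neq 4$. The cycle class map is injective on the subalgebra of $\mathrm{CH}^*(X)_{\mathbb Q}$ generated by divisors.*

No hyper-Kähler manifold with $b_2=4$ is known, and our method does not apply to that case.

The theorem is due to Beauville–Voisin [BV04] for K3 surfaces, to Voisin [Voi08] for varieties of lines on cubic fourfolds, to Fu [Fu15] for generalized Kummer varieties, and to Maulik–Neguţ [MN22] for Hilbert schemes of K3 surfaces. Rieß [Rie16] deduced it from the SYZ conjecture when $\mathrm{NS}(X)$ contains an isotropic vector. The essential case is therefore that of an anisotropic Néron–Severi lattice, where $X$ has no Lagrangian fibration. We treat it with the following result.

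**Theorem 1.2** (= Theorem 6.5)**.** *Let $X$ be a complex projective hyper-Kähler variety with $b_2(X)\geq 5$. There exist a projective deformation $Y$ of $X$, Brauer classes $\alpha$ and $\beta$, and an equivalence $D^b(Y,\alpha)\to D^b(X,\beta)$ whose kernel is a twisted vector bundle.*

For $\mathrm{K3}^{[n]}$-type such kernels come from work of Markman [Mar24] and Kapustka–Kapustka [KK23]. For OG10-type they were constructed by Hartlieb–Shah [HS26], from whom we take the idea of composing the transforms attached to two transverse Lagrangian fibrations. As in [Mar24], there is a consequence for homological motives.

**Corollary 1.3** (= Corollary 6.6)**.** *The Lefschetz standard conjecture holds for projective hyper-Kähler varieties with $b_2\geq5$.*

The difficulty in Theorem 1.2 is that the singular fibres of a Lagrangian fibration are not understood over loci of codimension at least $2$, yet they affect the second Chern class of the kernel. We bound this class from above by deforming $X$ in a non-commutative direction and using the properness of moduli spaces of sheaves. The Yang–Mills energy gives the opposite bound. Equality forces the singular set of the kernel to be trianalytic, and a symmetry argument then shows that it is empty.

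We use three results from recent preprints:

- a non-zero nef isotropic line bundle defines a Lagrangian fibration [EM26], [OA26a];
- the base of a projective Lagrangian fibration is $\mathbb P^n$ [OA26b], see also [FWZ26, §2.1];
- such a fibration has no multiple fibres in codimension $1$ [KV26].

The results are proven in the order in which they were stated. After some generalities on kernels in §2, we deduce Theorem 1.1 from Theorem 1.2 in §3. The kernel is constructed in §4 and §5, and Theorem 1.2 is proven in §6.

**Notation and conventions.** We work over $\mathbb C$. Hyper-Kähler manifolds are compact and irreducible, of dimension $2n$. We assume $n\geq2$, since both theorems are classical for K3 surfaces. Chow groups have complex coefficients, which is harmless for Theorem 1.1. We write $H^2_X=H^2(X,\mathbb R)$, identified with its dual by $q$. The symplectic form $\sigma$ is normalized by $q(\sigma,\bar\sigma)=1$. We freely use Fujiki's relation, the global Torelli theorem and the fact that the monodromy group has finite index in the orthogonal group; see [Huy12], [Mar11].

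## 2. Kernel bundles

**2.1.** We identify $\eta\in H^1(X,T_X)$ with $\eta\lrcorner\sigma\in H^{1,1}(X)$. Contraction with $\eta$ is a derivation of $H^*(X,\mathbb C)$. In degree $2$ it is given by
$$\sigma\mapsto\eta,\qquad x\mapsto -q(\eta,x)\bar\sigma\quad(x\in H^{1,1}),\qquad \bar\sigma\mapsto0 .$$
It commutes with the orthogonal projection $c\mapsto\bar c$ onto the subalgebra generated by $H^2$. This subalgebra is $\mathrm{Sym}^kH^2$ in degree $2k\leq 2n$.

**Lemma 2.2.** *Let $Y$ and $X$ be deformation equivalent, and let $\varphi\in H^2_Y\otimes H^2_X$ be non-zero of type $(2,2)$. Assume that $\varphi$ is annihilated by all pairs $(\eta,\tau\eta)$, where $\tau\colon H^1(T_Y)\to H^1(T_X)$ is a linear bijection. Then $\varphi$ is a real multiple of a Hodge isometry $\psi\colon H^2_Y\to H^2_X$ which preserves the positive cones.*

*Proof.* Write $\varphi=t\,\sigma\otimes\bar\sigma+\bar t\,\bar\sigma\otimes\sigma+\varphi'$. The hypothesis says that $\varphi'(\eta)=\bar t\,\tau\eta$ and ${}^t\varphi'(\tau\eta)=t\eta$. Hence $t\neq0$ and ${}^t\varphi'\circ\varphi'=|t|^2$. Take $\psi=\pm\varphi/|t|$. ∎

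**2.3.** Let $Y$ and $X$ be projective and deformation equivalent. A *kernel bundle* is a twisted vector bundle $\mathcal E$ on $Y\times X$ which induces an equivalence of twisted derived categories.

Let $r$ be its rank. We let $\kappa(\mathcal E)\in\mathrm{CH}^*(Y\times X)$ be the $r$-th root of $\mathrm{ch}(\mathcal E^{\otimes r}\otimes\det\mathcal E^{-1})$ with constant term $r$. Equivalently, it is the Chern character of $\mathcal E$ regarded as a bundle with trivial determinant on a product of $\mu_r$-gerbes. It depends only on the algebra $\mathcal End\,\mathcal E$. We write $\varphi$ for its Künneth component in $H^2_Y\otimes H^2_X$, and $\mathfrak F\colon H^*(Y)\to H^*(X)$ for the isomorphism induced by $\kappa(\mathcal E)\sqrt{\mathrm{td}}$.

**Proposition 2.4.** *Let $\mathcal E$ be a kernel bundle.*

(a) *We have $H^1(\mathcal End\,\mathcal E)=0$. The pair $(Y,\mathcal End\,\mathcal E)$ extends over the Kuranishi space of $X$, and the resulting map of germs $\mathrm{Def}(X)\to\mathrm{Def}(Y)$ is an isomorphism.*

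(b) *The class $\varphi$ is a non-zero multiple of an isometry $\psi$ as in Lemma 2.2, which matches the periods in this family. The class $c_2(\mathcal End\,\mathcal E)$ is invariant under $\mathfrak{so}(H^2_X)$, acting on $Y$ through $\psi$.*

*Proof.* As $\mathcal E$ gives an equivalence, the natural map $HH^i(Y)\to H^i(\mathcal End\,\mathcal E)$ is bijective. So $H^1$ vanishes and $H^2$ has dimension $b_2$. The traceless part $H^2(\mathcal End_0\mathcal E)$ then has dimension $b_2-2$.

Suppose that the obstruction class of $\eta\in H^1(T_Y)$ is a scalar $a\bar\sigma_Y+b\bar\sigma_X$. Restriction to $\{y\}\times X$ gives $b=0$. Then $\eta-a\bar\sigma_Y$ vanishes in $HH^2(Y)$, so $\eta=0$. Thus $H^1(T_Y)\to H^2(\mathcal End_0\mathcal E)$ is bijective, and the same holds for $X$. Since $\mathrm{Def}(X)$ and $\mathrm{Def}(Y)$ are smooth, (a) follows from the implicit function theorem.

Up to a non-zero constant, the $\sigma\otimes\bar\sigma$-component of $\varphi$ at $y\in Y$ is
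$$\textstyle\bigwedge^2T_yY\to\mathrm{Ext}^2(\mathcal E_y,\mathcal E_y)\xrightarrow{\ \mathrm{tr}\ }H^2(\mathcal O_X).$$
The first map is bijective and the second is surjective. So $\varphi\neq0$ and Lemma 2.2 applies. Finally, $\varphi$ and $c_2$ are Hodge classes at all points of the family, and the infinitesimal Weil operators of these points generate $\mathfrak{so}(H^2_X)$. ∎

The next observation is due to Markman [Mar24].

**Lemma 2.5.** *If $\mathcal E$ is an untwisted kernel bundle, then $\mathfrak F$ maps $H^k(Y)$ onto $H^{4n-k}(X)$ for all $k$.*

*Proof.* By [Tae23], $\mathfrak F$ identifies the Looijenga–Lunts–Verbitsky algebras, and the subalgebras generated by $H^2$. Hence $\mathfrak F(\mathrm{pt})$ lies in the orbit of highest weight vectors. Having degree $0$ component $r$, it is of the form $re^\lambda$. As $\kappa_1(\mathcal E)=0$, we have $\lambda=0$. The same holds for $\mathfrak F^{-1}$, so $\mathfrak F$ exchanges the lines spanned by $1$ and $\mathrm{pt}$. The grading operator spans the centre of their common stabilizer, and is therefore sent to its negative. ∎

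We express the conclusion by saying that $\mathfrak F$ *reverses degrees*.

## 3. Chow rings

**3.1.** Let $\mathfrak X\to\Delta$ be a smooth proper analytic family over a disc, with projective central fibre $X$. Derived restriction attaches a class in $K_0(X)$ to every bounded complex of coherent sheaves on $\mathfrak X$. This class is additive, and it vanishes for sheaves supported on $X$. So a morphism which is an isomorphism over a punctured disc yields an equality in $K_0(X)$.

The following is an analytic version of the specialization argument of Rieß [Rie14].

**Lemma 3.2.** *Let $\mathfrak X,\mathfrak X'$ be two such families with the same central fibre $X$. Let $\Gamma\subset\mathfrak X\times_\Delta\mathfrak X'$ be closed and flat over $\Delta$, and assume that it is the graph of an isomorphism for $t\ne0$. Then $\gamma=[\Gamma_0]$ acts on $\mathrm{CH}^*(X)$ as a graded ring automorphism fixing the Chern classes of $X$. If vector bundles $V,V'$ on the two families correspond under $\Gamma_t$ for uncountably many $t$, then $\gamma(\mathrm{ch}\,V_0)=\mathrm{ch}\,V'_0$.*

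*Proof.* Computing the Tor sheaves of $\mathcal O_\Gamma$ with itself and applying 3.1 gives
$$\textstyle(\mathrm{Sym}^2-\bigwedge^2)[\mathcal O_{\Gamma_0}]=[\mathcal O_{\Gamma_0}]\cdot\sum_i[\mathrm{pr}_1^*\Omega^i_X].$$
The left side is the second Adams operation. Hence $\mathrm{ch}(\mathcal O_{\Gamma_0})\,\mathrm{pr}_1^*\mathrm{td}_X$ is homogeneous of codimension $\dim X$, and so equals $[\Gamma_0]$. Thus the Chern character identifies $\gamma$ with the transform on $K_0(X)$ with kernel $\mathcal O_{\Gamma_0}$.

Over the punctured disc, $\mathcal O_\Gamma$ is inverse to its transpose and preserves the small diagonal and the tangent bundle. By 3.1, $\gamma$ is invertible, is multiplicative and fixes the Chern classes. For the last claim, choose $t$ at which the direct image of $\mathcal Hom(V|_\Gamma,V'|_\Gamma)$ commutes with base change. An isomorphism at $t$ extends to a morphism over the disc, and 3.1 applies again. ∎

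The construction is compatible with products, and with pull-back and push-forward along projections. We call such a $\gamma$ a *limit automorphism*.

**Proposition 3.3.** *Let $\Lambda\subset\mathrm{NS}(X)$ be an anisotropic lattice of rank $2$ containing an ample class, and let $D_1,D_2$ be an isotropic basis of $\Lambda_{\mathbb R}$. Let $\mathcal E_j$ be finitely many kernel bundles on varieties $Y_j\times X$, with isometries $\psi_j$. Then there are limit automorphisms $\gamma$ of $X$ and $\gamma_j$ of $Y_j$, and a real number $u>1$, such that:*

- *$\gamma D_1=uD_1$ and $\gamma D_2=u^{-1}D_2$;*
- *$\gamma_j$ acts on $\mathrm{NS}(Y_j)$ as $\psi_j^{-1}\gamma\psi_j$;*
- *$\gamma_j\times\gamma$ fixes $\kappa(\mathcal E_j)\in \mathrm{CH}^*(Y_j\times X)$.*

*Proof.* By Pell's equation there is a monodromy operator $g$ of infinite order which is trivial on $\Lambda^\perp$ and has $D_1,D_2$ as eigenvectors, with positive eigenvalues. Each $g_j=\psi_j^{-1}g\psi_j$ is rational and its eigenvalues are units. After replacing $g$ by a power, each $g_j$ is a monodromy operator of $Y_j$.

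Let $h\in\Lambda_{\mathbb Q}$ be a primitive ample class, and let $h_j$ be the primitive positive multiple of $\psi_j^{-1}h$. Choose an arc $s(t)$ of periods in $h^\perp$, centred at the period of $X$, whose very general point has Picard rank $1$. Note that $g$ fixes $s(0)$. By Proposition 2.4, each arc $g^ks(t)$ yields families $X^k_t$, $Y^k_{j,t}$ and Azumaya algebras $\mathcal A^k_{j,t}$ deforming $\mathcal End\,\mathcal E_j$, over a disc depending on $k$.

For very general $t$, the Torelli theorem gives isomorphisms $X^0_t\cong X^k_t$ and $Y^0_{j,t}\cong Y^k_{j,t}$ inducing $g^k$ and $g_j^k$. The relative cycle spaces have countably many components, each proper over the disc. So after a finite base change these isomorphisms come from subspaces $\Gamma$ as in Lemma 3.2.

We claim that $\mathcal A^k_{j,t}$ is slope semistable for $k\geq k_0$ and $t$ small and very general. A subsheaf has first Chern class $(b\,g_j^kh_j,\ a\,g^kh)$ with $a,b\in\mathbb Z$. Fix continuous families of Kähler classes $\omega_s$ and of Hermitian metrics over a compact neighbourhood of the origin in $\mathrm{Def}(X)$. Restrict the subsheaf to a general slice $\{y\}\times X^k_t$. The curvature bounds its degree, so
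$$a\,q(g^kh,\omega_{g^ks(t)})\leq C,$$
with $C$ independent of $k$. Since $q(g^kh,\omega_{s(0)})\to\infty$, we get $a\leq0$ for $k$ large and $t$ small. Likewise $b\leq0$, which proves the claim.

Now regard these algebras as living on $Y^0_{j,t}\times X^0_t$, polarized by $h_j+h$. They have $c_1=0$, and the degree of $c_2$ is independent of $k$ by Proposition 2.4(b). By Matsusaka's theorem and [Lan04, Theorem 4.4], the varieties and the underlying bundles form a bounded family. Hence so do the algebras. They are rigid, as $H^1(\mathcal A^k_{j,t})=0$. The number of their isomorphism classes is therefore bounded independently of $t$.

Take a sufficiently large finite set of integers $k\geq k_0$, and a common disc. By the pigeonhole principle there are $k\neq k'$ such that $\mathcal A^k_{j,t}\cong\mathcal A^{k'}_{j,t}$ for all $j$ and uncountably many $t$. Apply Lemma 3.2 to the families with indices $k$ and $k'$, in the order for which $u>1$. ∎

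**Theorem 3.4.** *Let $X$ be a projective hyper-Kähler variety with $b_2(X)\neq4$. The cycle class map is injective on the subalgebra of $\mathrm{CH}^*(X)$ generated by divisors.*

*Proof.* By [Bea07] we must show that $D^{n+1}=0$ for all isotropic $D\in\mathrm{NS}(X)_{\mathbb C}$. It suffices to do so for a Zariski dense set of them. We may assume that the Picard rank is at least $2$, so that $b_2\geq5$.

*The isotropic case* ([Rie16]). If $\mathrm{NS}(X)$ is isotropic, the rational isotropic vectors are Zariski dense. Let $L$ be an isotropic line bundle, and deform $(X,L)$ over a disc whose very general fibre has Picard rank $1$. On that fibre $L^{\pm1}$ is nef, so some power $L^k$ has $n+1$ sections without common zero [EM26]. These sections extend over the disc. Applying 3.1 to their Koszul complex gives $(1-[L^{-k}])^{n+1}=0$ on $X$. Hence $c_1(L)^{n+1}=0$.

*The anisotropic case.* By Theorem 6.5 there are a kernel bundle $\mathcal E$ on some $Y\times X$ for which $\mathfrak F$ reverses degrees, and an ample class $h$ on $X$ such that $\psi^{-1}h$ is ample. Let $\Lambda\ni h$ be any sublattice of $\mathrm{NS}(X)$ of rank $2$, with isotropic real basis $D_1,D_2$. As $\Lambda$ varies these vectors are Zariski dense in the isotropic cone, so it suffices to prove $D_1^{n+1}=0$.

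Put $E_i=\psi^{-1}D_i$ and $x=x_1E_1+x_2E_2$. If $x$ is the class of a sufficiently ample line bundle $L_x$, Serre vanishing shows that
$$\mathcal E^x=R\,\mathrm{pr}_{13*}\bigl(\mathcal E_{12}^\vee\otimes \mathrm{pr}_2^*L_x\otimes\mathcal E_{23}\bigr),$$
formed on $X\times Y\times X$, is a twisted vector bundle on $X\times X$. It is a kernel bundle, since up to a shift it represents a conjugate of $-\otimes L_x$.

Let $o\in\mathrm{CH}_0(X)$ be the top Todd class, which has degree $n+1$. Put $\kappa=\kappa(\mathcal E)$ and $w=\mathrm{td}_Y\cdot\kappa(\mathcal E^\vee)_*(o)$. With $\mathcal E$ normalized to have trivial determinant, Grothendieck–Riemann–Roch gives
$$P(x):=\mathrm{ch}(\mathcal E^x)_*(o)=\kappa_*(e^xw)=\sum_{a,b\geq0}p_{ab}\,x_1^ax_2^b,\qquad p_{ab}=\frac{\kappa_*(E_1^aE_2^bw)}{a!\,b!}.$$
This is a polynomial of degree at most $2n$ with coefficients in $\mathrm{CH}^*(X)$.

As $\mathfrak F$ reverses degrees, the cohomology class of $P(x)\sqrt{\mathrm{td}_X}$ is a non-zero multiple of $\mathfrak F(e^x)$. Its components of degrees $0$ and $2$ are therefore non-zero constant multiples of $q(x)^n$ and $q(x)^{n-1}\psi(x)$. In particular $p_{nn}$ is a unit of $\mathrm{CH}^*(X)$. Moreover, for some constant $c\neq0$,
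$$k(x):=\kappa(\mathcal E^x)_*(o)=e^{-s(x)}P(x),\qquad s(x)=c\Bigl(\frac{D_1}{x_2}+\frac{D_2}{x_1}\Bigr).$$
Thus $k(x)=\sum k_{ab}x_1^ax_2^b$ is a Laurent polynomial with exponents in $[-2n,2n]$.

Choose finitely many sufficiently ample classes $x^{(j)}$ such that Laurent polynomials of this shape are determined by their values there. Apply Proposition 3.3 to $\mathcal E$ and the $\mathcal E^{x^{(j)}}$. All limit automorphisms of $X$ fix $o$. The invariance of $\kappa$ gives $\gamma p_{ab}=u^{a-b}p_{ab}$, whence $\gamma k_{ab}=u^{a-b}k_{ab}$. The invariance of the $\kappa(\mathcal E^{x^{(j)}})$ shows that $\gamma$ fixes each $k(x^{(j)})$, hence each $k_{ab}$. So $k_{ab}=0$ for $a\neq b$, and
$$P(x)=e^{s(x)}\sum_j k_{jj}\,(x_1x_2)^j .$$
Comparing terms of highest total degree gives $k_{jj}=0$ for $j>n$ and $k_{nn}=p_{nn}$. The coefficient of $x_1^nx_2^{-1}$ on the right is then $p_{nn}(cD_1)^{n+1}/(n+1)!$. It vanishes because $P$ is a polynomial. Since $p_{nn}$ is a unit, $D_1^{n+1}=0$. ∎

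## 4. Lagrangian fibrations

The rest of the article proves Theorem 1.2. We fix a deformation class with $b_2\geq5$, and begin by choosing a convenient member.

**Lemma 4.1.** *The class contains a projective $X$ whose Néron–Severi lattice is isotropic of rank $3$ and whose Kähler cone is the whole positive cone.*

*Proof.* By [AV15], [AV20] there is a constant $C$ such that the Kähler cone is the positive cone whenever $\mathrm{NS}(X)$ represents no integer in $[-C,-1]$. Choose a primitive sublattice $\Lambda'\subset H^2(X,\mathbb Z)$ of signature $(3,2)$. It has discriminant $d>0$ and contains a primitive isotropic vector $l$.

Let $p\equiv-1\pmod{8\,C!\,d}$ be prime. Modulo $p$, the integers $d,1,\dots,C$ are squares and $-1$ is not. Choose an isotropic plane $\Pi\ni l$ in $\Lambda'/p$. The values of $q$ on $\Pi^\perp$ are $d$ times squares, so none is congruent to an integer in $[-C,-1]$. Complete $l$ to a basis $l,a,b$ of $\Pi^\perp$, and lift $a,b$ so that $\langle l,a,b\rangle$ has signature $(1,2)$. The saturation of this lattice reduces to $\Pi^\perp$. By surjectivity of the period map it is the Néron–Severi lattice of some $X$. ∎

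**4.2.** Until Theorem 6.5, $X$ is this variety. Choose non-proportional nef isotropic classes $l_1,l_2$. They define Lagrangian fibrations $f_i\colon X\to B_i\cong\mathbb P^n$. The map $(f_1,f_2)$ is finite because $l_1+l_2$ is ample. We fix an ample line bundle $L$ whose class $\theta$ is not in the span of $l_1,l_2$.

In this section $f\colon X\to B$ is either fibration, $l$ is its class, and $U\subset B$ is the locus of smooth fibres. By [Mat00], [Mat05], $f$ is flat, all components of its fibres are Lagrangian, and $R^if_*\mathcal O_X\cong\Omega^i_B$. Our choice of $X$ has three consequences.

(i) Every effective divisor is nef, and every big divisor is ample.

(ii) For every prime divisor $D\subset B$, the divisor $f^*D$ is integral. Indeed, a component is nef and orthogonal to $l$, hence proportional to $l$, hence a union of fibres. The multiplicity is $1$ by [KV26].

(iii) If $Z\subset X$ is an effective cycle of codimension $2$ lying over a subset of codimension $2$, then $\overline{[Z]}=a\,l^2$ with $a\geq0$.

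To see (iii), note that the class of a curve in a fibre lies in the closed positive cone and in $l^\perp$, so it is proportional to $l$. Hence $l^\perp\cap\mathrm{NS}(X)$ pulls back to zero on a resolution of any fibre component. So does the transcendental lattice, as the component is Lagrangian. Therefore $\int_Z l^{n-2}x^n$ is a non-negative multiple of $q(x,l)^n$. This means that $l^{n-2}\overline{[Z]}=a\,l^n$ in $\mathrm{Sym}^nH^2$.

**4.3.** Over $U$, the variety $X$ is a torsor under an abelian scheme $A$. Choose a polarization $\lambda\colon\hat A\to A$ with $2\lambda\circ\phi_L=[N]$ for some integer $N$. Let $\Theta$ be the pull-back of the Poincaré bundle along the graph of $\lambda$, and let $G$ be the Fourier–Mukai transform of $\Theta^{-1}[n]$.

The bundle $G$ on $A$ is symmetric. On each fibre it is simple and semi-homogeneous, with slope $\theta/N$ and Euler characteristic $1$; in particular it is projectively flat and slope stable [Muk78]. Its pull-back $\mathcal K$ under the difference map $X_U\times_UX_U\to A$ is the kernel of an autoequivalence of $D^b(X_U)$. We write $\mathcal K_y$ for the corresponding sheaves on $X$.

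For $b\in B$ and $\xi\in T^*_bB$, let $t_\xi$ be the time-one flow of $\sigma^{-1}(f^*\xi)$ on the scheme $X_b$. These flows commute. Let $A_b\subset\mathrm{Aut}(X_b)$ be the Zariski closure of the group they form, and put $P_a=a^*L\otimes L^{-1}$ for $a\in A_b$.

The line bundles $P_a$ are $A_b$-invariant. Indeed, over a small ball $P_{t_\xi}$ is the exponential of a section of $R^1f_*\mathcal O_X$. The flows act trivially on this torsion-free sheaf, as they do so over $U$.

We call a sheaf $F$ on $X_b$ *balanced* if $(Na)^*F\cong F\otimes P_a$ for all $a\in A_b$. The elements $a$ with this property form a closed subgroup, so it suffices to test the flows. The sheaves $\mathcal K_y$ are balanced.

The following estimate adapts arguments of Ngô [Ngo10] and Arinkin [Ari13].

**Lemma 4.4.** *Let $Y$ be a variety over an open subset of $B$, with fibres of dimension $n$. Let $(F_y)_{y\in Y}$ be a flat family of balanced sheaves on the fibres of $f$. Assume that $A_b$ acts on $Y_b$, with $F_{ay}\cong a_*F_y$. Then the set of pairs $(y,y')$ with $\mathrm{Ext}^*_X(F_y,F_{y'})\neq0$ has dimension at most $2n$.*

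*Proof.* Let $S\subset B$ be irreducible and let $b\in S$ be general. The locus where $df$ has rank less than $\dim S$ has image of dimension less than $\dim S$. So every $A_b$-orbit in $X_b$ has dimension at least $\dim S$. Choose a closed orbit $O$. It is an abelian variety, of dimension $g\geq\dim S$.

Let $F,F'$ be balanced sheaves on $X_b$. Choose a smooth variety $T$ dominating $A_b$ over which the isomorphisms $(Na)^*F\cong F\otimes P_a$ and $(Na)^*F'\cong F'\otimes P_a$ exist in families. Let $c\in A_b$. By the see-saw principle, $(Na)^*P_c\cong P_c\otimes\ell_c$ on $T\times X_b$. Here $\ell_c$ is the pull-back of $P_c|_O$ along a dominant map $T\to O$ independent of $c$.

Suppose that $\mathrm{Ext}^*_X(F,F'\otimes P_c)\neq0$. By the Koszul resolution of $X_b$, some $H=\mathrm{Ext}^i_{X_b}(F,F'\otimes P_c)$ is non-zero. Translating both sheaves by $Na$ gives $H\otimes\mathcal O_T\cong H\otimes\ell_c$, so $\ell_c$ is torsion. The map $\mathrm{Pic}^0(O)\to\mathrm{Pic}(T)$ has countable kernel, as one sees on a compactification of $T$. Since $L|_O$ is ample, such elements $c$ lie in countably many cosets of a subgroup of codimension $g$.

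Now fix $y\in Y_b$, and let $Z_y\subset Y_b$ be the closed set of $y'$ with non-zero Ext groups. For every $y'$, the set of $a$ with $ay'\in Z_y$ has codimension at least $g$ in $A_b$. Computing in two ways the dimension of the preimage of $Z_y$ in $A_b\times Y_b$ gives $\dim Z_y\leq n-g$. So the pairs over general points of $S$ form a set of dimension at most $\dim S+n+(n-g)\leq2n$. ∎

**4.5.** Let $\mathcal M$ be the projective moduli scheme of $L$-semistable sheaves on $X$ with the Hilbert polynomial $P$ of $\mathcal K_y$. Since $P(0)=1$, all these sheaves are stable and there is a universal family. The variety $X_U$ is open in $\mathcal M$; let $M$ be its closure. The sheaves in $M$ are supported on fibres. They are simple, so functions on $B$ act on them by scalars, which defines a morphism $M\to B$. Let $B^\circ\subset B$ be the open set over which its fibres have dimension $n$. The complement has codimension at least $2$. We write $M^\circ$ and $X^\circ$ for the preimages of $B^\circ$.

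**Proposition 4.6.** *The variety $M^\circ$ is open in $\mathcal M$ and isomorphic to $X^\circ$. The universal sheaf induces an autoequivalence of $D^b(X^\circ)$.*

*Proof.* Pull-back by flows and tensor product with the $P_a$ preserve stability. As $\mathcal M$ is separated, all sheaves in $M$ are balanced and $A_b$ acts on $M_b$. By Lemma 4.4, the locus of non-vanishing Ext groups in $M^\circ\times M^\circ$ has dimension at most $2n$.

We apply the criterion of Bridgeland–Maciocia [BM02, §6], in the quasi-projective form used in [BKR01]. For an irreducible component of a fine moduli space of dimension $\dim X$, it requires only that this locus have dimension at most $\dim X+1$. It shows that $M^\circ$ is smooth, open in $\mathcal M$, has trivial canonical bundle, and is derived equivalent to $X^\circ$ through the universal sheaf.

Hence $M^\circ$ and $X^\circ$ are isomorphic in codimension $1$. An ample divisor on $M$ transforms into a big divisor on $X$, which is ample by 4.2(i). So $M^\circ\cong X^\circ$. ∎

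We normalize the universal sheaf so that it extends $\mathcal K$, and keep this notation. It is flat over $X^\circ$, its fibres are pure, and its general fibre is Cohen–Macaulay. It therefore satisfies Serre's condition $S_2$. Let $\overline{\mathcal K}$ be its $S_2$-extension to $W=X\times_BX$.

**Lemma 4.7.** *The sheaf $\overline{\mathcal K}$ is invariant under the exchange of the two factors.*

*Proof.* The symmetry of $G$ gives an isomorphism $v\colon\mathcal K\to{}^t\mathcal K$ over $U$. We must show that it extends as an isomorphism over the generic point of each prime divisor $D\subset B\setminus U$. We work étale locally there. By 4.2(ii), every component of a general fibre over $D$ is met by sections. Given sections $a,b$, let $\iota$ be one of the maps $x\mapsto x+b-a$ and $x\mapsto a+b-x$. It is an isomorphism in codimension $1$.

*The map $\iota$ is regular.* Otherwise $\iota^*L$ is not relatively ample. By the cone and base-point-free theorems, a general fibre over $D$ then contains a rational curve on which $\iota^*L$ has degree at most $0$. The closed orbits in this fibre are abelian varieties of dimension at least $n-1$. So the translates of the curve cover a component of the fibre. This is absurd, since $\iota^*L$ is big on each component.

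*The map $\iota$ preserves $L$ numerically.* Restrict to a disc transverse to $D$. The class $V=\iota^*L-L$ vanishes on the smooth fibres, so by the Clemens–Schmid sequence it is a combination of components of the central fibre. These components have the same $L$-degree by 4.2(ii), and $\iota$ permutes them. Hence
$$\textstyle 0=V\cdot\bigl((\iota^*L)^n-L^n\bigr)=V^2\cdot\sum_i(\iota^*L)^iL^{n-1-i}.$$
By Zariski's lemma, $V$ is a multiple of the fibre.

Thus $\iota^*\mathcal K_b$ and $\mathcal K_a$ are families of stable sheaves. Their canonical isomorphism over $U$ extends as an isomorphism after multiplication by a power of an equation of $D$. Let $\nu(a,b)$ be the exponent for the translation. Then $\nu(a,b)+\nu(b,c)=\nu(a,c)$. For $x\mapsto2a-x$ the exponent is $0$, because the isomorphism is an involution. So the exponent for $x\mapsto a+b-x$ is also $\nu(a,b)$.

Along the section $b$, this last isomorphism is the value of $v$ at $(a,b)$. Consequently, for general sections, $\nu(a,b)$ depends only on the components met by $a$ and $b$. By additivity $\nu(a,b)=\nu_a-\nu_b$, for a function on the set of components. The subset on which this function is maximal is monodromy invariant. By 4.2(ii) the monodromy is transitive, so $\nu=0$ and $v$ extends. ∎

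## 5. Quantization

**5.1.** We now use both fibrations, and add an index $i=1,2$ to the objects of §4. Let $\overline{\mathcal K}{}_1^\dagger=\mathcal Ext^n_{X\times X}(\overline{\mathcal K}_1,\mathcal O)$. The projection
$$\pi\colon X\times_{B_1}X\times_{B_2}X\to X\times X,\qquad(y,x,y')\mapsto(y,y'),$$
is finite and flat. We define
$$\mathcal E=\bigl(\pi_*(\overline{\mathcal K}{}_1^\dagger\otimes\overline{\mathcal K}_2)\bigr)^{\vee\vee}.$$

Let $\mathcal R$ be the perfect complex on $X_1^\circ\times X_2^\circ$ with fibres $R\mathrm{Hom}_X(\mathcal K_{1,y},\mathcal K_{2,y'})[n]$. A pure sheaf is Cohen–Macaulay outside codimension $2$ in its support, and $\mathcal K_{i,y}$ is Cohen–Macaulay for $y$ outside a divisor. Hence, outside a subset of codimension $3$ of $X_1^\circ\times X_2^\circ$, the complex $\mathcal R$ is a vector bundle and agrees with $\mathcal E$.

For general fibres $F_1,F_2$ of $f_1,f_2$ we have
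$$\mathcal E|_{F_1\times F_2}\cong\bigoplus_{x\in F_1\cap F_2}\mathcal K_{1,x}^\vee\boxtimes\mathcal K_{2,x}.\tag{1}$$
The summands are projectively flat, slope stable and pairwise non-isomorphic, and they have the same $c_1/\mathrm{rk}$.

Let $c^{(1)},c^{(2)}\in H^4(X)$ and $\varphi\in H^2\otimes H^2$ be the Künneth components of $c_2(\mathcal End\,\mathcal E)$. Let $q^\vee\in\mathrm{Sym}^2H^2$ be dual to $q$. The next statement is the key step.

**Proposition 5.2.** *We have $\overline{c^{(i)}}\in\mathbb R\,q^\vee-a_il_i^2$ with $a_i\geq0$. Moreover $\varphi\in\mathbb R\psi$ for a real Hodge isometry $\psi$ which preserves the positive cone and satisfies $\psi(l_1)\in\mathbb R\,l_2$.*

The proof is given in 5.6, after two lemmas.

**5.3.** We consider flat deformations of $\mathcal O_X$ as an algebroid stack over $\mathbb C[t]/t^k$. Their tangent space is
$$\textstyle HH^2(X)=H^2(\mathcal O_X)\oplus H^1(T_X)\oplus H^0(\bigwedge^2T_X),$$
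of dimension $b_2$. We use the following facts.

(Q1) Every deformation extends to the next order, and $HH^2(X)$ acts transitively on the extensions. This follows from formality [Kon01], [Yek15] and from the unobstructedness theorem for polyvector fields on Calabi–Yau manifolds [BK98].

(Q2) The obstruction to extending a perfect complex with reduction $F$ lies in $\mathrm{Ext}^2(F,F)$. Changing the extension by $\zeta\in HH^2(X)$ changes it by $\chi_F(\zeta)=\langle\zeta,\exp\mathrm{at}(F)\rangle$; see [Low08], [Tod09].

(Q3) The perfect complexes on a deformation form a smooth and proper dg category [LVdB13]. So the simple ones without negative self-extensions have a moduli space, compatible with base change [TV07]. In particular $\mathcal M_i$ acquires a canonical thickening, which need not be flat.

By Proposition 4.6, the relative $\mathcal Ext^2$ of $\mathcal K_i$ with itself is $\bigwedge^2T_{X_i^\circ}$. Its space of sections is one-dimensional. So $\zeta\mapsto(\chi_{\mathcal K_{i,y}}(\zeta))_y$ is a linear form $\pi_i$ on $HH^2(X)$.

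If $\eta\in H^1(T_X)$ and $\pi_i(\eta)=0$, then $\eta$ annihilates $\mathrm{ch}_n(\mathcal K_{i,y})$, which is a non-zero multiple of $l_i^n$. Hence $q(\eta,l_i)=0$. So on $H^1(T_X)$ the form $\pi_i$ is a non-zero multiple of $q(\cdot,l_i)$.

Next, $\chi_{L^{m}}=e_0+e_1m+e_2m^2$, for linear forms $e_0,e_1,e_2$. Each is non-zero on exactly one of the three summands of $HH^2(X)$, and $e_1$ is a multiple of $q(\cdot,\theta)$. By the choice of $\theta$, the forms $\pi_1,\pi_2,e_0,e_1,e_2$ are independent. Put
$$V=\ker\pi_1\cap\ker\pi_2,\qquad V_{m,m'}=V\cap\ker\chi_{L^{-m}}\cap\ker\chi_{L^{-m'}} .$$
Then $\dim V=b_2-2$, and the subspaces $V_{m,m'}$ with $m'\gg m\gg0$ span $V$.

For $\zeta\in V$, the class $\chi_{\mathcal K_i}(\zeta)\in\mathrm{Ext}^2(\mathcal K_i,\mathcal K_i)$ vanishes locally on the parameter space. It thus defines an element of $H^1(\mathcal Ext^1)=H^1(X_i^\circ,T)$, linear in $\zeta$. Up to sign this is the Kodaira–Spencer class $\eta_i(\zeta)$ of the first order thickening of $M_i^\circ$.

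**Lemma 5.4.** *The maps $\eta_1,\eta_2$ are injective on $V$.*

*Proof.* If $\eta_2(\zeta)=0$, then $\chi_{\mathcal K_2}(\zeta)$ is a scalar class $\delta\in H^2(X_2^\circ,\mathcal O)$. Consider $\mathcal R|_{\{y\}\times X_2^\circ}$. By naturality, $\zeta$ acts on it in the same way through $\mathcal K_2$ and through $\mathcal K_{1,y}$. The second action is zero, since $\pi_1(\zeta)=0$. As $\mathcal R$ has non-zero rank, taking the trace gives $\delta=0$.

Since $\mathcal K_2$ induces an equivalence, $\zeta$ vanishes on $X_2^\circ$. But $HH^2(X)\to HH^2(X_2^\circ)$ is injective. For $H^0(\bigwedge^2T)$ and $H^1(T)$ this holds because the complement has codimension $2$. For $H^2(\mathcal O_X)=H^1(B_2,\Omega^1)$ it follows by restricting to a general line in $B_2$. The argument for $\eta_1$ is the same. ∎

**Lemma 5.5.** *Let $\mathfrak M$ be a projective scheme over $R=\mathbb C[[t]]$. Assume that its special fibre contains $X^\circ$ as an open subset, along which $\mathfrak M$ is smooth over $R$. Then there is a smooth projective $\mathfrak X$ over $R$ with special fibre $X$, such that $X^\circ$ has isomorphic Zariski neighbourhoods in $\mathfrak M$ and in $\mathfrak X$.*

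*Proof.* Let $\mathfrak Y$ be a resolution of the component of $\mathfrak M$ containing $X^\circ$. We choose it to be an isomorphism along $X^\circ$, and such that the closure $Y_0$ of $X^\circ$ is smooth. Let $H$ be the pull-back of a very ample divisor. Its restriction to $X^\circ$ extends to a divisor $H_X$ on $X$, which is ample by 4.2(i).

Every prime divisor in $Y_0\setminus X^\circ$ is exceptional over $X$, so it occurs with positive coefficient in $K_{Y_0}=\mathrm{div}(\sigma^n)$. Put $\mathcal L=j(K_{\mathfrak Y}+Y_0)+H$. For $j$ large and all $d\geq0$, we then have
$$H^0(Y_0,d\mathcal L)=H^0(X,dH_X).$$

We use the twisted lower semicontinuity of plurigenera [Tak07, Theorem 3.1]. For a smooth component $Y_0$ of the special fibre and a semiample $H'$, sections of $mK_{Y_0}+H'$ extend to sections of $m(K_{\mathfrak Y}+Y_0)+H'$. In particular, on the generic fibre,
$$h^0(\mathfrak Y_{\mathrm{gen}},d\mathcal L)\geq h^0(X,dH_X).$$
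The theorem is stated over a disc. The inequality passes to $R$ by spreading out and upper semicontinuity.

Let $S_d\subset H^0(\mathfrak Y_{\mathrm{gen}},d\mathcal L)$ be the $R$-lattice of sections regular along $X^\circ$. Then $S_d/tS_d$ injects into $H^0(X^\circ,dH_X)=H^0(X,dH_X)$. By the inequality this map is bijective. So $\bigoplus_dS_d$ is a flat deformation of the section ring of $(X,H_X)$. Let $\mathfrak X$ be its Proj.

The rational map $\mathfrak Y\dashrightarrow\mathfrak X$ is birational, since $\mathcal L$ is big on the generic fibre. It is defined and étale along $X^\circ$, so it is an open immersion there. ∎

**5.6.** *Proof of Proposition 5.2.* Let $m'\gg m\gg0$ and $\zeta\in V_{m,m'}$. We extend $\zeta$ to a deformation over $R$ such that $L^{-m}$ and $L^{-m'}$ deform, and such that the thickenings of $M_1^\circ$ and $M_2^\circ$ are smooth.

This is done order by order. For each line bundle the obstruction lies in $H^2(\mathcal O_X)$. For $M_i^\circ$, choose local smooth liftings to the next order. The obstructions to extending the universal family over them glue to a section of $\bigwedge^2T_{X_i^\circ}$, whose vanishing gives smoothness. So there are four obstructions, each in a one-dimensional space. By (Q1), (Q2) and the independence of $\pi_1,\pi_2,\chi_{L^{-m}},\chi_{L^{-m'}}$, they can be cancelled simultaneously.

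By (Q3) we obtain proper formal schemes over $R$ with special fibres $\mathcal M_i$. Taking Hom from the two deformed line bundles into the universal object gives twisted vector bundles $\mathcal G,\mathcal G'$ on each. The line bundle $(\det\mathcal G')^{P(m)}\otimes(\det\mathcal G)^{-P(m')}$ is untwisted. On $\mathcal M_i$ it is the ample line bundle of Simpson's construction [HL10, §8.1]. By Grothendieck's existence theorem the formal schemes come from projective $R$-schemes $\mathfrak M_i$. Likewise, the relative $R\mathrm{Hom}$ of the two universal objects, tensored with its dual, comes from a perfect complex on $\mathfrak M_1\times_R\mathfrak M_2$ extending $\mathcal R\otimes\mathcal R^\vee$.

Lemma 5.5 gives deformations $\mathfrak X_1,\mathfrak X_2$ of $X$. In particular $\eta_i(\zeta)\in H^1(X,T_X)$. Restrict the perfect complex to the open set where it is a vector bundle, transport it, and extend it to a reflexive sheaf $\mathcal A$ on $\mathfrak X_1\times_R\mathfrak X_2$. Its special fibre $\mathcal A_0$ is torsion-free, with double dual $\mathcal End\,\mathcal E$. The two agree on $X_1^\circ\times X_2^\circ$ outside codimension $3$. Hence
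$$c_2(\mathcal A_0)=c_2(\mathcal End\,\mathcal E)+[Z_1\times X]+[X\times Z_2],$$
with $Z_i$ *effective* and supported on $X\setminus X_i^\circ$.

Since $\mathcal A_0$ deforms, this class is annihilated by $(\eta_1(\zeta),\eta_2(\zeta))$. So $\varphi$ is annihilated by this pair. By 4.2(iii) we also have
$$\eta_i(\zeta)\,\lrcorner\,\bigl(\overline{c^{(i)}}+a_i(\zeta)\,l_i^2\bigr)=0\quad\text{for some }a_i(\zeta)\geq0.\tag{2}$$

The $V_{m,m'}$ span $V$. So by Lemma 5.4 each $\eta_i$ is an isomorphism $V\to H^1(X,T_X)$.

Write $\overline{c^{(i)}}=e\,q^\vee+b$ with $b\in\mathrm{Sym}^2H^{1,1}$. Then $\eta\lrcorner\overline{c^{(i)}}$ is a fixed non-zero multiple of $b(\eta)\bar\sigma$. By (2) and linearity, the image of $b$ lies in $\mathbb C\,l_i$, so $b=-a_il_i^2$. Choosing $\zeta\in V_{m,m'}$ with $q(\eta_i(\zeta),l_i)\neq0$ gives $a_i=a_i(\zeta)\geq0$.

If $\varphi=0$, any $\psi$ with the stated properties will do. Otherwise Lemma 2.2 provides $\psi$. By (1), $\varphi$ vanishes on $F_1\times F_2$, which means that $q(\psi l_1,l_2)=0$. Orthogonal isotropic vectors of the Lorentzian space $H^{1,1}(X,\mathbb R)$ are proportional. ∎

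## 6. Hyperholomorphic sheaves

**Lemma 6.1.** *The sheaf $\mathcal E$ is slope stable for the Kähler class $(\omega,\psi\omega)$, where $\omega=l_1+\varepsilon\theta$ and $0<\varepsilon\ll1$.*

*Proof.* Let $\mathcal S$ be a proper non-zero saturated subsheaf. Write
$$(\delta_1,\delta_2)=c_1(\mathcal S)/\mathrm{rk}\,\mathcal S-c_1(\mathcal E)/\mathrm{rk}\,\mathcal E,\qquad \delta=\delta_1+\psi^{-1}\delta_2 .$$
We must show that $q(\delta,\omega)<0$.

By (1), $\mathcal E$ is semistable on the slices of $F_1\times F_2$, so $q(\delta_i,l_i)\leq0$. If both numbers vanish, then $\mathcal S|_{F_1\times F_2}$ is a partial sum in (1). This is impossible: the cover $X\to B_1\times B_2$ is irreducible, so monodromy permutes the summands transitively. As the denominators are bounded, $q(\delta,l_1)\leq-c$ for a constant $c>0$. Finally $q(\delta,\theta)$ is bounded above, because $(\theta,\psi\theta)$ is a Kähler class. ∎

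We give the first factor the hyper-Kähler structure with Kähler class $\omega$, and the second the one whose Kähler classes are the images under $\psi$. Recall that a subset is *trianalytic* if it is analytic for all induced complex structures.

A positive-dimensional trianalytic subvariety is symplectic along its smooth locus, and its singular locus is trianalytic. So a trianalytic subset of a fibre of $f_i$ is finite. Likewise, a trianalytic subset of $X$ containing a component of such a fibre is all of $X$.

The next proof follows Verbitsky [Ver99], with an inequality in place of the invariance of $c_2$.

**Proposition 6.2.** *On the locus where $\mathcal E$ is locally free, $\mathcal End\,\mathcal E$ carries a hyperholomorphic connection. The set $\mathrm{Sing}(\mathcal E)$ is trianalytic.*

*Proof.* By [BS94], $\mathcal E$ has a Hermite–Einstein metric with square-integrable curvature, smooth outside $\mathrm{Sing}(\mathcal E)$. Let $\mathrm F$ be the curvature of $\mathcal End\,\mathcal E$. Its Chern–Weil form is a closed current representing $c_2=c_2(\mathcal End\,\mathcal E)$ [SW15]. For each induced complex structure $J$, the Kähler energy identity reads
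$$\|\mathrm F\|^2=C\int c_2\,\omega_J^{4n-2}+\|\Lambda_J\mathrm F\|^2+4\|\mathrm F_J^{0,2}\|^2,$$
with $C>0$ independent of $J$. For the given structure $I$ the last two terms vanish.

We evaluate the integral with Proposition 5.2. The contributions of $q^\vee$ and $\varphi$ do not depend on $J$. The contribution of $l_i^2$ is a positive constant times $q(l_i,\omega_J)^2$, which is maximal for $J=I$. Since $a_i\geq0$,
$$\int c_2\,\omega_I^{4n-2}\leq\int c_2\,\omega_J^{4n-2}.$$
Therefore the last two terms vanish for all $J$, and the connection is hyperholomorphic.

By [BS94, Theorem 2], for each $J$ the bundle extends to a $J$-holomorphic reflexive sheaf, and the metric is smooth wherever that sheaf is locally free. So its singular set is the set across which the connection does not extend, and does not depend on $J$. Finally $\mathcal E$ and $\mathcal End\,\mathcal E$ have the same singular set, since a reflexive module over a regular local ring is free if its endomorphism module is free [AG60, Theorem 4.4]. ∎

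**Proposition 6.3.** *The sheaves $\overline{\mathcal K}_1$ and $\overline{\mathcal K}_2$ are Cohen–Macaulay, and $\mathcal E$ is locally free.*

*Proof.* Let $\Sigma_1\subset W_1$ and $\Sigma_2\subset W_2$ be the non-Cohen–Macaulay loci of $\overline{\mathcal K}{}_1^\dagger$ and $\overline{\mathcal K}_2$. We claim that
$$\mathrm{Sing}(\mathcal E)=\pi\{(y,x,y'):(y,x)\in\Sigma_1\text{ or }(x,y')\in\Sigma_2\}.\tag{3}$$

Work with analytic germs at $(y,x,y')$. Choose finite maps from $W_1$ and $W_2$ to $X\times\mathbb C^n$, over the middle factor $X$. They turn the two sheaves into reflexive modules on a smooth germ. Let $N_1,N_2$ be their pull-backs to $X\times\mathbb C^n\times\mathbb C^n$. As $\pi$ is finite, (3) says that $(N_1\otimes N_2)^{\vee\vee}$ is free if and only if $N_1$ and $N_2$ are. One direction is clear. Conversely, if it is free then so is its endomorphism module. By the trace, this module has $\mathrm{End}(N_i)$ as a direct summand. So $N_i$ is free by [AG60], and (3) holds.

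Fix $y_0$ over $U_1$, and put $Z=\{y':(y_0,y')\in\mathrm{Sing}(\mathcal E)\}$. This set is trianalytic. It is a proper subset, as it misses $f_2^{-1}(U_2)$.

Suppose that $(x,y')\in\Sigma_2$. By (3), the slice of $\mathrm{Sing}(\mathcal E)$ over $y'$ contains the $f_1$-fibre through $x$. Being trianalytic, the slice is all of $X$. This has two consequences.

First, $y'\in Z$. Hence the second projection of $\Sigma_2$ lies in $Z$. By Lemma 4.7, so does the first.

Second, apply (3) to points $y$ over $U_1$, where $\Sigma_1$ plays no role. It shows that $\{x':(x',y')\in\Sigma_2\}$ meets every smooth fibre of $f_1$. So this set has dimension $n$, and contains a component of a fibre of $f_2$.

That component lies in $Z$, which forces $Z=X$, a contradiction. Thus $\Sigma_2=\emptyset$, and in the same way $\Sigma_1=\emptyset$. By duality $\overline{\mathcal K}_1$ is Cohen–Macaulay as well. ∎

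**Proposition 6.4.** *Each $\overline{\mathcal K}_i$ induces an autoequivalence of $D^b(X)$. Hence $\mathcal E$ is a kernel bundle.*

*Proof.* We treat $\overline{\mathcal K}=\overline{\mathcal K}_2$; the other case is the same. Being Cohen–Macaulay, it is flat over $X$, with Cohen–Macaulay fibres $\overline{\mathcal K}_y$.

We first check the hypotheses of Lemma 4.4. Let $\xi$ be a holomorphic $1$-form on a ball in $B_2$. Over $B_2^\circ$, the families $(1\times t_{N\xi})^*\overline{\mathcal K}$ and $\overline{\mathcal K}\otimes P_{t_\xi}$ differ by a line bundle on the parameter space. Their relative Hom sheaf is reflexive of rank $1$, hence a line bundle everywhere. The evaluation map is then an isomorphism by the $S_2$ property. The same argument applies to $(t_\xi\times t_\xi)^*\overline{\mathcal K}$ and $\overline{\mathcal K}$.

Let $Q$ be the perfect complex on $X\times X$ with fibres $R\mathrm{Hom}(\overline{\mathcal K}_y,\overline{\mathcal K}_{y'})$. It has amplitude $[0,2n]$, and by Lemma 4.4 its support has codimension at least $2n$. By the acyclicity lemma, $Q[2n]$ is a Cohen–Macaulay sheaf of pure dimension $2n$. In particular $\mathrm{Hom}(\overline{\mathcal K}_y,\overline{\mathcal K}_{y'})\neq0$ at every point of its support.

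Let $\mathcal E_y$ be the restriction of $\mathcal E$ to $X\times\{y\}$. It is the transform of $\overline{\mathcal K}_y$ by $\overline{\mathcal K}{}_1^\dagger$, and this transform is an equivalence over $U_1$. A non-zero map $\overline{\mathcal K}_y\to\overline{\mathcal K}_{y'}$ has image of dimension $n$, so it is non-zero over $U_1$ and gives a non-zero map $\mathcal E_y\to\mathcal E_{y'}$. On the other hand, $\mathrm{Hom}(\mathcal E_y,\mathcal E_{y'})=0$ if $f_2(y)\neq f_2(y')$.

For fixed $y$, the set of $y'$ with $\mathrm{Hom}(\mathcal E_y,\mathcal E_{y'})\neq0$ is trianalytic. Indeed, in each induced complex structure the holomorphic sections of a hyperholomorphic bundle are the parallel ones. This set lies in a fibre of $f_2$, so it is finite.

Every component of the support of $Q$ therefore dominates $X$. Over $U_2$ the sheaf $Q[2n]$ is a line bundle on the diagonal. Being Cohen–Macaulay, it is so everywhere. The Bondal–Orlov–Bridgeland criterion now shows that $\overline{\mathcal K}$ induces an equivalence. Up to a shift, $\mathcal E$ represents the composite of one of the two equivalences with the inverse of the other. ∎

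We can now prove Theorem 1.2, in the form used in §3.

**Theorem 6.5.** *Let $X$ be any projective hyper-Kähler variety with $b_2\geq5$. There are a projective deformation $Y$ of $X$ and a kernel bundle on $Y\times X$ for which $\mathfrak F$ reverses degrees. Moreover, $X$ has an ample class $h$ such that $\psi^{-1}h$ is ample.*

*Proof.* Let $X_0$ be the variety of Lemma 4.1 and let $\mathcal E$ be the kernel bundle on $X_0\times X_0$. By Proposition 2.4, $\varphi\neq0$, so $\psi$ is a multiple of a rational map, and $c_2(\mathcal End\,\mathcal E)$ is invariant under $\mathfrak{so}(H^2)$. By Lemma 2.5, $\mathfrak F$ reverses degrees. These properties are preserved by parallel transport.

We deform $\mathcal E$ along twistor lines as in [Mar24]. Choose a very general Kähler class $\omega_X$ on $X$. By Lemma 6.1 and the openness of stability, we may also choose a very general Kähler class $\omega_0$ on $X_0$ such that $\mathcal E$ is stable for $(\psi^{-1}\omega_0,\omega_0)$. The twistor lines of $\omega_0$ and $\omega_X$ are joined by a chain of twistor lines, in which consecutive lines meet at manifolds with trivial Picard group [Huy12]. On the first factor we follow the chain obtained by applying $\psi^{-1}$. This is possible because at the junctions the Kähler cone is the positive cone.

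A stable twisted bundle with $SU(2)$-invariant discriminant is projectively hyperholomorphic, so it extends over the twistor line and remains stable [Ver96]. At a junction all twisted subsheaves have the same slope, so stability does not depend on the Kähler class. We may thus continue along the whole chain. We reach a twisted bundle on some $Y\times X$, and $\psi^{-1}\omega_X$ is a Kähler class on $Y$.

The manifold $Y$ is projective, since a multiple of $\psi$ is a rational isomorphism of Hodge structures. The dimensions of the groups $H^i(\mathcal E_y^\vee\otimes\mathcal E_{y'})$ are constant along twistor lines [Ver96]. So the twisted Bondal–Orlov–Bridgeland criterion [Cal00] shows that we have a kernel bundle; this argument is from [KK23].

Finally, the orthogonal projection of a Kähler class to $\mathrm{NS}_{\mathbb R}$ is ample, and $\psi$ commutes with these projections. Take for $h$ a multiple of a rational class close to the projection of $\omega_X$. ∎

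**Corollary 6.6.** *The Lefschetz standard conjecture holds for projective hyper-Kähler varieties with $b_2\geq5$.*

*Proof.* Let $\ell$ be a Lefschetz operator on $Y$, and let $k\leq 2n$. The maps $\mathfrak F$ and $\mathfrak F^{-1}$ are algebraic. So $\mathfrak F\circ\ell^{2n-k}\circ\mathfrak F^{-1}$ is an algebraic correspondence inducing an isomorphism $H^{4n-k}(X)\to H^k(X)$. This suffices by [Kle68, Theorem 2.9]. ∎
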